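# Null controllability of the semilinear heat equation in the Fernández-Cara–Zuazua gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $\partial_t y-\Delta y\pm y\log^p(1+|y|)=v1_\omega$ is globally null controllable for every $p\le2$. This holds in every dimension, in arbitrarily short time, and from any open set $\omega$. The range $3/2\le p\le 2$ was left open by Fernández-Cara and Zuazua in 2000. For regular dissipative nonlinearities we show that the exact threshold is the Keller–Osserman condition. For the focusing sign we reach $p\le3$, which includes equations with single-point blow-up. The proof adapts Vodev's splitting of a rough potential in a Carleman estimate. The regular part of the potential is here the nonlinearity evaluated along the Carleman weight.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a bounded connected open set with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. Write $L=\partial_t-\Delta$ and $Q=(0,T)\times\Omega$. We consider

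$$Ly+f(x,y)=v1_\omega\ \text{ in }Q,\qquad y=0\ \text{ on }(0,T)\times\partial\Omega,\qquad y(0)=y_0. \tag{1}$$

Throughout, $f$ is real-valued, measurable in $x$, and locally Lipschitz in its second variable uniformly in $x$, with $f(\cdot,0)\in L^\infty(\Omega)$. A *trajectory* is a weak solution $y\in L^\infty(Q)\cap L^2(0,T;H^1_0)\cap C([0,T];L^2)$ for some control $v\in L^\infty(Q)$.

We call (1) **controllable** if, for every $T>0$, every $y_0\in L^\infty(\Omega)$ and every trajectory $y^*$ on $[0,T]$, there is a trajectory $y$ with $y(0)=y_0$ and $y(T)=y^*(T)$. When $f(\cdot,0)=0$, this includes small-time global null controllability.

### Previous results

The following is known for $f=f(s)$.

* Fernández-Cara and Zuazua [8] proved controllability when $f(s)=o(|s|\log^{3/2}|s|)$. Barbu [2] independently proved null controllability under the same growth and a sign condition.
* Let $p>2$ and $\Omega\setminus\overline\omega\ne\emptyset$. Null controllability fails for the even function $\int_0^{|s|}\log^p(1+\tau)\,d\tau$ [8]. It fails in small time for $s\log^p(1+|s|)$ (Aniţa and Tataru [1]).
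* Le Balc'h [13] proved null controllability in *large* time when $f(0)=0$, $f(s)=o(|s|\log^2|s|)$, $f>0$ on $(0,\infty)$ and $\int^\infty ds/f<\infty$. He explicitly leaves aside small time, the endpoint $p=2$, and the focusing nonlinearity $-s\log^p(1+|s|)$.

The range $3/2\le p\le2$ is posed as an open problem in [8]. It is still recorded as open in [15] and, in November 2026, in [19].

The exponent $3/2$ comes from the factor $\exp(C\|V\|_\infty^{2/3})$ in the cost of controlling $L+V$. That factor is optimal for systems in even dimensions [6]. Better bounds hold for regular potentials [18], but the relevant potential $f(y)/y$ depends on the unknown, and its derivatives are not suitably bounded.

### New results

**Theorem 1.** *Equation (1) is controllable in each of the following cases.*

* **(a)** $f(s)=\kappa s\log^p(1+|s|)$, *with* $\kappa\in\mathbb R$ *and* $0\le p\le2$.
* **(b)** $f(s)=-\kappa s\log^p(1+|s|)$, *with* $\kappa>0$ *and* $2<p\le3$.
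* **(c)** $f(x,s)=\kappa(x)s\log^p(1+|s|)$, *with* $\kappa\in C^{0,\alpha}(\overline\Omega)$, $0<\alpha\le1$ *and* $0\le p\le(3+\alpha)/2$.
* **(d)** $f$ *is arbitrary, with* $|f(x,s)|\le C|s|(\log|s|)^{3/2}(\log\log|s|)^2$ *for large* $|s|$.

*A function as in (d) may also be added to $f$ in (a), (b) or (c).*

By [1], part (a) is sharp for $\kappa>0$. In case (b), uncontrolled solutions can blow up at a single point [9, 14]. A control located far from that point nevertheless prevents the blow-up. So the obstruction found in [8] for $p>2$ does not follow from growth alone.

**Theorem 2.** *Let $\Omega\setminus\overline\omega\neq\emptyset$. Let $f(0)=0$ and $f(s)=s\,g(\log|s|)$ for large $|s|$, where $g$ is $C^1$ and $0<g(u)\le ug'(u)\le Cg(u)$ for large $u$. If*

$$\int^\infty\frac{du}{\sqrt{g(u)}}=\infty,$$

*then (1) is controllable. Otherwise (1) is not globally null controllable in small time.*

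The negative half uses the classical Keller–Osserman barrier [11, 16]. The positive half is new.

Both theorems rest on one criterion. Call $H\in C^\infty([1,\infty))$ **admissible** if

$$H(u)\ge u,\qquad uH'(u)\ge\tfrac12H(u),\qquad |u^jH^{(j)}(u)|\le CH(u)\ \ (j=1,2,3),\qquad\int_1^\infty\frac{du}{H(u)}=\infty .$$

Examples are $u$ and $u\log(e+u)$.

**Theorem 3.** *Suppose there are an admissible $H$, a number $u_0\ge2$, a function $g\in C^1(\overline\Omega\times[u_0,\infty))$ and a nondecreasing function $D\ge0$ such that, for $x\in\Omega$ and $u\ge u_0$,*

$$\Big|\frac{f(x,s)}s-g(x,u)\Big|\le C\frac{H(u)^2}{\sqrt u}\quad\text{for }s=\pm e^u, \tag{A1}$$

$$|\nabla_xg(x,u)|\le CH(u)^2,\qquad|\partial_ug(x,u)+D(u)|\le C\frac{H(u)^2}{u}, \tag{A2}$$

$$D(2u)\le CD(u),\qquad D(u)\le C\frac{H(u)^2}{\log^2u}. \tag{A3}$$

*Then (1) is controllable.*

Only Theorem 1(b) needs $D\neq0$. A separate elementary argument settles the large-time endpoint left open in [13].

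**Proposition 4.** *Let $f\in C^1(\mathbb R)$ satisfy $f(0)=0$, $f>0$ on $(0,\infty)$, $\int_1^\infty ds/f<\infty$, and $f(s)\le Cs\log^2s$ for large $s>0$. Then there is $T_*$ such that every $y_0\in L^\infty(\Omega)$ can be steered to $0$ in time $T_*$.*

This covers $\int_0^{|s|}\log^2(1+\tau)\,d\tau$. Using the symmetry $y\mapsto-y$, it also covers $\pm|s|\log^2(1+|s|)$.

**What is not proved.** Condition (A1) restricts the even part of $f$. We therefore do not obtain small-time controllability for $|s|\log^p(1+|s|)$ with $3/2<p\le2$, nor under a growth bound alone in that range. We do not claim that the exponents in Theorem 1(b) and (c) are optimal.

### The method

To prove resolvent estimates for Hölder potentials, Vodev [17] splits the potential in two, in a way that depends on the large parameter. The regular part is kept in the conjugated operator, where only its first derivative matters, and essentially only from one side, as in Datchev [5]. The rough part is small enough to be absorbed. For a Carleman weight of size $\tau$, this allows a regular part with gradient of size $\tau^2$ and a rough part of size $\tau^{3/2}$.

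We make such a splitting for the unknown potential $f(y)/y$. Informally, write $y=e^wz$, where $w$ is the Carleman weight and $z$ has size about one. For $f(y)=y\log^p|y|$,

$$e^{-w}f(e^wz)\approx w^pz+pw^{p-1}z\log|z|.$$

The potential $w^p$ is smooth and does not depend on $y$. The remainder is smaller by a full power of $w$, even near the zeros of $z$.

The function $\psi$ and the duality argument below come from Fursikov and Imanuvilov [10]. Fixed points on the source term in Carleman-weighted spaces are used, up to the exponent $3/2$, in [3, 7].

## 2. Reduction and choice of the weight

Sections 2–6 prove Theorem 3. We often omit $x$ from $f(x,\cdot)$.

### Reduction to a source problem

Fix $y_0$ and a trajectory $y^*$ with control $v^*$. Once $y$ meets $y^*$ it can follow it, so we may decrease $T$. We assume that $T\le1$ and that the solution $y^0$ with data $(y_0,v^*)$ is bounded on $[0,T]$.

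Choose a smooth $\chi(t)$ equal to $1$ for $t\le T/3$ and to $0$ for $t\ge2T/3$. Put $\bar y=\chi y^0+(1-\chi)y^*$. Then

$$L\bar y+f(\bar y)=v^*1_\omega-F,\qquad \bar y(0)=y_0,\qquad\bar y(T)=y^*(T), \tag{2}$$

where

$$F=\chi f(y^0)+(1-\chi)f(y^*)-f(\bar y)-\chi'(y^0-y^*).$$

The function $F$ is bounded and vanishes for $t\notin[T/3,2T/3]$.

From now on $\lambda$ is a large parameter. Constants $c,C>0$ and those implicit in $O(\cdot)$ may depend on all the data above, including $T$ and $\bar y$. **They never depend on $\lambda$.**

### Normalization of $g$

Put $M(u)=H(u)^2/u$. Admissibility implies that $H$ and $M$ are nondecreasing, that $H(2u)\le CH(u)$, and that $H$ grows at most polynomially.

Multiply $g$ by a smooth cutoff in $u$ that vanishes near $u_0$ and equals $1$ for $u\ge u_0+1$. Extend $g$ and $D$ by zero to $u<u_0$. Then (A1) holds for $u\ge u_0+1$. Moreover, whenever $u\ge u_0$ and $-\infty<\tau\le2u$,

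$$|\nabla_xg(x,\tau)|\le CH(u)^2,\quad|\partial_ug(x,\tau)+D(\tau)|\le CM(u),\quad|g(x,\tau)|\le Cu\big(D(\tau)+M(u)\big). \tag{3}$$

The third bound follows by integrating the second.

### The weight

Fix a ball $\omega_0\Subset\omega$ and put $Q_0=(0,T)\times\omega_0$. By [10, Lemma 1.1] (see also [4, Lemma 2.68]) there is $\psi\in C^\infty(\overline\Omega)$ with

$$0<\psi\le1\text{ in }\Omega,\qquad\psi=0\text{ on }\partial\Omega,\qquad|\nabla\psi|\ge c\text{ on }\overline\Omega\setminus\omega_0.$$

Let $W$ solve $W'=H(W)$ with $W(0)=1$. Since $\int^\infty du/H=\infty$, it exists on all of $[0,\infty)$. This is the only use of the divergence condition. Also $W(\tau)\ge e^\tau$. Define

$$\theta=\frac1{t(T-t)},\qquad U=W(\lambda(5+\psi)),\qquad\xi=\theta e^{\lambda(2+\psi)},$$

$$w=U+\xi-\theta e^{4\lambda},\qquad V=g(x,w).$$

Then $\nabla w=a\nabla\psi$ and $\nabla a=b\nabla\psi$, where

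$$a=\lambda\big(H(U)+\xi\big),\qquad b=\lambda^2\big(H(U)H'(U)+\xi\big).$$

Finally, set

$$N=D(w)+M(U),\qquad B=D(w)+b,\qquad\Gamma=a\sqrt B.$$

**Lemma 5.** *For large $\lambda$ we have $w\ge0$ when $T/3\le t\le2T/3$, and the following bounds hold on $Q$:*

$$e^{5\lambda}\le U,\qquad w\le U\le H(U)\le a/\lambda,\qquad1\le\theta\le a, \tag{4}$$

$$b\ge\lambda a/2,\qquad b\ge\lambda^2M(U)/2,\qquad b\le Ca^2,\qquad|\Delta a|+|\Delta^2w|\le Ca^2b/\lambda, \tag{5}$$

$$|w_t|\le a^2/\lambda^2,\qquad|a_t|\le a^2,\qquad|w_{tt}|\le Ca^3, \tag{6}$$

$$N\le CB,\qquad\sqrt N\log a\le Ca/\lambda,\qquad|V|\le CaB/\lambda, \tag{7}$$

$$B\le Ca^2,\qquad c\lambda a\le\Gamma\le Ca^2,\qquad a^3\le2\Gamma^2/\lambda. \tag{8}$$

*For each fixed large $\lambda$, the functions $V$, $\theta e^w$ and $\Gamma e^w$ are bounded on $Q$.*

*Proof.* The bounds (4) are immediate. On $[T/3,2T/3]$ we have $w\ge e^{5\lambda}-Ce^{4\lambda}\ge0$.

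The first two bounds in (5) follow from $H'(U)\ge H(U)/(2U)\ge1/2$. For the others, put $k=\lambda H(U)/U$, so that $\lambda\le k\le a/U\le a/\lambda$. Differentiating $W'=H(W)$ gives

$$|W^{(j)}|\le CH(W)^j/W^{j-1}\quad(j=2,3,4),\qquad W''\ge H(W)^2/(2W).$$

Hence $b\le Cka$, $|\nabla b|\le Ckb$ and $|\nabla^2b|\le Ck^2b$. Since $\Delta w=b|\nabla\psi|^2+a\Delta\psi$, we get $|\Delta a|+|\Delta^2w|\le Ck^2b$. This proves (5).

For (6), use $|\theta'|\le\theta^2$, $|\theta''|\le C\theta^3$ and $\theta^2e^{4\lambda}\le\xi^2\le a^2/\lambda^2$.

The first bound in (7) follows from (5). The third then follows from (3), which gives $|V|\le CUN$. For the second, (A3) and $w\le U$ give $\sqrt N\le CH(U)/\log U$. The function $s/\log s$ increases for $s\ge e$, we have $\lambda\le U$, and $H$ grows at most polynomially. Therefore

$$\frac a{\log a}\ge\frac{\lambda H(U)}{\log(\lambda H(U))}\ge c\lambda\frac{H(U)}{\log U}\ge c\lambda\sqrt N.$$

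The bounds (8) follow from (5) and (7).

For the last assertion, note that $w\le\max U-\theta$, that $a/\theta$ is bounded for fixed $\lambda$, and that $g(x,u)=0$ for $u\le u_0$. ∎

## 3. A Carleman estimate containing the regular part

Let $\mathcal D$ be the space of $q\in C^\infty(\overline Q)$ that vanish on the lateral boundary and near $t=0$ and $t=T$. Unmarked norms and integrals are over $Q$, and the norms are $L^2$ norms. Define

$$Pq=e^w(-\partial_t-\Delta+V)(e^{-w}q).$$

**Proposition 6.** *For large $\lambda$ and all $q\in\mathcal D$,*

$$\|\Gamma q\|^2\le C\|Pq\|^2+C\|\Gamma q\|_{L^2(Q_0)}^2. \tag{9}$$

*Proof.* Write $P=S+A$, where

$$Sq=-\Delta q+mq,\qquad m=w_t-|\nabla w|^2+V,\qquad Aq=-q_t+2\nabla w\cdot\nabla q+(\Delta w)q.$$

Integration by parts gives

$$2\int mq\,Aq=\int(m_t-2\nabla w\cdot\nabla m)q^2$$

and

$$2\int(-\Delta q)Aq=4\int\nabla^2w(\nabla q,\nabla q)-\int(\Delta^2w)q^2-2\int_0^T\!\!\int_{\partial\Omega}\partial_nw\,(\partial_nq)^2.$$

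Here $n$ is the outer normal, so $\partial_nw=a\,\partial_n\psi\le0$. Also

$$\nabla^2w=b\,\nabla\psi\otimes\nabla\psi+a\nabla^2\psi\ge-Ca\,\mathrm{Id}.$$

It follows that

$$\|Pq\|^2\ge\|Sq\|^2-C_1\int a|\nabla q|^2+\int Eq^2, \tag{10}$$

where $E=m_t-2\nabla w\cdot\nabla m-\Delta^2w$. Explicitly, with the derivatives of $g$ evaluated at $(x,w)$,

$$E=4\nabla^2w(\nabla w,\nabla w)-2(\partial_ug)|\nabla w|^2+\Big[w_{tt}-4\nabla w\cdot\nabla w_t-2\nabla w\cdot\nabla_xg+(\partial_ug)w_t-\Delta^2w\Big].$$

We estimate these terms using (3) and Lemma 5.

* The first term is $4a^2b|\nabla\psi|^4+O(a^3)$.
* The second is $2a^2D(w)|\nabla\psi|^2+O(a^2M(U))$, and $a^2M(U)\le2\Gamma^2/\lambda^2$.
* The first three terms in the bracket are $O(a^3)$.
* The fourth is $O(Na^2/\lambda^2)$, and the fifth is $O(a^2b/\lambda)$.

By (7) and (8), therefore,

$$E=4a^2b|\nabla\psi|^4+2a^2D(w)|\nabla\psi|^2+O(\Gamma^2/\lambda). \tag{11}$$

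To treat the gradient term in (10), use the identity

$$\int a|\nabla q|^2=\int aq\,Sq+\int\big(\tfrac12\Delta a-am\big)q^2.$$

Lemma 5 gives $a^2+|\Delta a|+a|m|\le C\Gamma^2/\lambda$. Hence

$$C_1\int a|\nabla q|^2\le\|Sq\|^2+C\lambda^{-1}\|\Gamma q\|^2.$$

Combining this with (10), (11) and the lower bound on $|\nabla\psi|$, we obtain

$$\|Pq\|^2\ge c\|\Gamma q\|_{L^2(Q\setminus Q_0)}^2-C\lambda^{-1}\|\Gamma q\|^2.$$

This gives (9) for large $\lambda$. ∎

## 4. The linear control problem

Let $W^{2,1}_r(Q)$ be the space of functions with two space derivatives and one time derivative in $L^r(Q)$.

**Proposition 7.** *For large $\lambda$ there is a linear map $\phi\mapsto(z,\nu)$ from $L^2(Q)$ to $L^2(Q)^2$, with $\nu=0$ outside $Q_0$, such that*

$$\|z\|+\|\nu\|+\|a^{-2}z\|_{L^{2+4/d}(Q)}\le C\|\phi\|. \tag{12}$$

*The function $Y=e^wz$ belongs to $W_2^{2,1}(Q)$, vanishes on the lateral boundary, and satisfies*

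$$LY+VY=e^w\Gamma(\phi+\nu),\qquad Y(0)=Y(T)=0. \tag{13}$$

*For fixed $\lambda$, the map $\phi\mapsto Y$ is compact from $L^2(Q)$ to $L^2(Q)$.*

*Proof.* **Existence.** By (9), the functional

$$(Pq,-\Gamma q|_{Q_0})\longmapsto\int\Gamma\phi q,\qquad q\in\mathcal D,$$

is well defined on a subspace of $L^2(Q)\times L^2(Q_0)$ and has norm at most $C\|\phi\|$. Let $(z,\nu)$ be its Riesz representative in the closure of that subspace, and extend $\nu$ by zero. This pair is linear in $\phi$, and $\|z\|+\|\nu\|\le C\|\phi\|$.

Since $e^{-w}\mathcal D=\mathcal D$, we have

$$\int Y(-\partial_t-\Delta)q=\int Gq\quad(q\in\mathcal D),\qquad G:=e^w\Gamma(\phi+\nu)-VY.$$

By the last assertion of Lemma 5, $G$ and $\theta Y$ belong to $L^2(Q)$.

Let $e_j$ be the Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\mu_j$. Test with $q=\eta(t)e_j(x)$, where $\eta\in C_c^\infty(0,T)$. The Fourier coefficients then satisfy $Y_j'+\mu_jY_j=G_j$, so $Y_j\in H^1(0,T)$. Since $\theta Y_j\in L^2(0,T)$, we must have $Y_j(0)=Y_j(T)=0$.

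Thus $Y$ is the strong solution of the Dirichlet problem $LY=G$, $Y(0)=0$, and (13) holds. For fixed $\lambda$ the map $\phi\mapsto Y$ is bounded into $W_2^{2,1}(Q)$, and hence compact into $L^2(Q)$.

**Higher integrability.** Put $\sigma=w+2\log a$ and $\zeta=e^{-\sigma}Y=a^{-2}z$. Multiplying (13) by $e^{-2\sigma}Y$ gives, for almost every $t$,

$$\frac12\frac d{dt}\int_\Omega\zeta^2+\int_\Omega|\nabla\zeta|^2=\int_\Omega\big(|\nabla\sigma|^2-\sigma_t-V\big)\zeta^2+\int_\Omega a^{-2}\Gamma(\phi+\nu)\zeta.$$

By Lemma 5, $|\nabla\sigma|^2+|\sigma_t|+|V|\le Ca^3$ and $a^{-2}\Gamma\le C$. So the right side is at most $C\int_\Omega(z^2+\phi^2+\nu^2)$.

Since $\theta^2|\zeta|\le|z|$, there are times $t_j\to0$ with $\|\zeta(t_j)\|_{L^2(\Omega)}\to0$. Integrating from $t_j$ and passing to the limit yields

$$\|\zeta\|_{L^\infty(0,T;L^2)}+\|\zeta\|_{L^2(0,T;H^1_0)}\le C\|\phi\|.$$

The intersection of these two spaces embeds in $L^{2+4/d}(Q)$ [12, Ch. II, §3]. This proves (12). ∎

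## 5. The nonlinear remainder

For $(t,x)\in Q$ and $z\in\mathbb R$, define

$$R(t,x,z)=e^{-w}\big(f(x,\bar y+e^wz)-f(x,\bar y)\big)-Vz.$$

**Lemma 8.** *For large $\lambda$, almost every $(t,x)$ and all $z\in\mathbb R$,*

$$|R(t,x,z)|\le\frac{C\,\Gamma}{\lambda}\Big(1+|z|+|a^{-2}z|^{1+2/d}\Big). \tag{14}$$

*Proof.* By (A1), (A3), (3) and the polynomial growth of $H$, there is $n\ge1$ with

$$|g(x,u)|\le C(1+u_+)^n,\qquad|f(x,s)|\le C(1+|s|)(1+\log_+|s|)^n. \tag{15}$$

Consequently $|f(\bar y+Y)-f(\bar y)|\le C|Y|(1+\log_+|Y|)^n$ for all real $Y$. Indeed, this follows from the local Lipschitz bound when $|Y|\le1$, and from (15) otherwise. Hence

$$|R|\le C|z|\big(1+w_++\log_+|z|\big)^n. \tag{16}$$

Set $K=d(n+6)$. Recall that $w\le a$ and $\Gamma/\lambda\ge ca\ge c$. There are four cases.

**Case 1: $|z|\le a^{-K}$.** By (16), $|R|\le Ca^{n-K}\le C$.

**Case 2: $|z|\ge a^K$.** Now $a\le|z|^{1/K}$, so (16) gives

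$$|R|\le C|z|^{1+n/K}\le Ca^{-6}|z|^{1+(n+6)/K}\le C|a^{-2}z|^{1+2/d}.$$

**Case 3: $a^{-K}<|z|<a^K$ and $w\le4K\log a$.** By (16), $|R|\le C|z|\log^na\le Ca|z|$.

**Case 4: $a^{-K}<|z|<a^K$ and $w>4K\log a$.** Put $y=\bar y+e^wz$ and $\ell=\log|y|$. For large $\lambda$ we have $e^w|z|\ge a^{3K}\ge2\|\bar y\|_\infty$. Therefore

$$\tfrac12e^w|z|\le|y|\le2e^w|z|,\qquad|\ell-w|\le2K\log a\le w/2.$$

In particular $u_0+1\le w/2\le\ell\le2w\le2U$. By (A1),

$$\Big|\frac{f(x,y)}y-g(x,\ell)\Big|\le CH(U)\sqrt{M(U)}\le C\frac a\lambda\sqrt N.$$

Between $\ell$ and $w$ we have $|\partial_ug|\le D(2w)+CM(U)\le CN$, by (3) and (A3). So (7) gives

$$|g(x,\ell)-g(x,w)|\le CN\log a\le C\frac a\lambda\sqrt N.$$

Since $a\sqrt N\le C\Gamma$, we conclude that $|f(y)-Vy|\le C\lambda^{-1}\Gamma|y|$. Now write

$$R=e^{-w}\big(f(y)-Vy\big)+e^{-w}\big(V\bar y-f(\bar y)\big).$$

The first term is $O(\Gamma|z|/\lambda)$. The second is $O(e^{-w}(1+w)^n)=O(1)$.

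Thus (14) holds in every case. ∎

## 6. Proof of Theorem 3

### The fixed point

Let $\mathcal B$ be the closed unit ball of $L^2(Q)$. For $\phi\in\mathcal B$, take $z$ from Proposition 7 and set

$$\mathcal T\phi=\Gamma^{-1}\big(e^{-w}F-R(\cdot,\cdot,z)\big).$$

We have $w\ge0$ on the support of $F$, and $\Gamma\ge c\lambda$. Together with (12) and (14), this gives

$$\|\mathcal T\phi\|\le\frac C\lambda\Big(1+\|z\|+\|a^{-2}z\|_{L^{2+4/d}}^{1+2/d}\Big)\le\frac{C'}\lambda.$$

Fix $\lambda$ so large that $\mathcal T\mathcal B\subset\mathcal B$.

In the weak topology, $\mathcal B$ is compact, convex and metrizable. To check that $\mathcal T$ is continuous for this topology, let $\phi_j\rightharpoonup\phi$ in $\mathcal B$. By Proposition 7, the corresponding functions $e^wz_j$ converge to $e^wz$ in $L^2(Q)$. Every subsequence therefore has a further subsequence along which $z_j\to z$ almost everywhere, and hence $\mathcal T\phi_j\to\mathcal T\phi$ almost everywhere. The sequence $\mathcal T\phi_j$ is bounded in $L^2$, so $\mathcal T\phi_j\rightharpoonup\mathcal T\phi$.

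The Schauder–Tychonoff theorem gives a fixed point of $\mathcal T$. For this fixed point, (13) becomes

$$LY=J+e^w\Gamma\nu,\qquad J:=F+f(\bar y)-f(\bar y+Y),\qquad Y(0)=Y(T)=0. \tag{17}$$

### Boundedness away from $\omega_0$

Let $\mathcal C$ be the set of $\eta\in C^\infty(\overline\Omega)$ that vanish near $\overline{\omega_0}$. For $\eta\in\mathcal C$,

$$L(\eta Y)=\eta J-2\nabla\eta\cdot\nabla Y-Y\Delta\eta, \tag{18}$$

with zero initial and boundary values.

Suppose that $\eta Y\in W_r^{2,1}(Q)$ for all $\eta\in\mathcal C$. This is true for $r=2$. Let $r'\in[r,\infty)$ satisfy $1/r'>1/r-1/(d+2)$. By the parabolic Sobolev embedding [12, Ch. II, §3], $Y$ and $\nabla Y$ belong to $L^{r'}((0,T)\times\Omega')$ for every compact $\Omega'\subset\overline\Omega\setminus\overline{\omega_0}$.

The condition on $r'$ is a strict inequality, and (15) gives $|J|\le C_\varepsilon(1+|Y|^{1+\varepsilon})$ for every $\varepsilon>0$. So $J$ belongs to the same spaces. Maximal regularity [12, Ch. IV, §9] applied to (18) now gives $\eta Y\in W^{2,1}_{r'}(Q)$ for all $\eta\in\mathcal C$.

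After finitely many steps we reach $r>d+2$. Then $Y$, $\nabla Y$ and $J$ are bounded on $(0,T)\times\Omega'$ for every such $\Omega'$.

### The controlled trajectory

Choose $\eta\in\mathcal C$ equal to $1$ outside a compact subset of $\omega$, and put $y=\bar y+\eta Y$. This function is bounded, with $y(0)=y_0$ and $y(T)=y^*(T)$. By (2) and (18),

$$Ly+f(y)=v^*1_\omega+\Big[\eta J-F-f(\bar y)+f(\bar y+\eta Y)-2\nabla\eta\cdot\nabla Y-Y\Delta\eta\Big].$$

The bracket is bounded, and it vanishes outside $\omega$ by the definition of $J$. Hence $y$ is a trajectory. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 1

In all cases take $H(u)=u\log(e+u)$. Then (A1) tolerates any error of size $O(u^{3/2}\log^2u)$. This proves (d), with $g=D=0$, and it also accounts for the last sentence of the theorem. For the other cases, note that $\log^p(1+e^u)=u^p+O(1)$.

**(a)** Take $g=\kappa u^p$ and $D=0$. Then $|g'|\le Cu$, so (A2) holds.

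**(b)** Take $g=-\kappa u^p$ and $D=\kappa pu^{p-1}$. Then $g'+D=0$, and (A3) holds because $p-1\le2$.

**(c)** As in [17], we mollify at a scale tied to the large parameter. Extend $\kappa$ to a bounded $C^{0,\alpha}$ function on $\mathbb R^d$. Its standard mollification $\kappa_\delta$ at scale $\delta$ satisfies

$$|\kappa-\kappa_\delta|\le C\delta^\alpha,\qquad|\nabla\kappa_\delta|+|\partial_\delta\kappa_\delta|\le C\delta^{\alpha-1}.$$

Take $D=0$ and $g(x,u)=u^p\kappa_\delta(x)$ with $\delta=u^{-1/2}$. Since $p\le(3+\alpha)/2$,

$$|\kappa u^p-g|\le Cu^{p-\alpha/2}\le Cu^{3/2},\qquad|\nabla_xg|\le Cu^{p+(1-\alpha)/2}\le Cu^2,\qquad|\partial_ug|\le Cu^{p-1}\le Cu.$$

Theorem 3 applies in each case. ∎

### Proof of Theorem 2

**The divergent case.** Fix a large $u_0$ and redefine $g(u)=g(u_0)u/u_0$ on $[1,u_0]$. The function $h=u+\sqrt g$ satisfies $h/2\le uh'\le Ch$ almost everywhere.

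We claim that $\int^\infty du/h=\infty$. Otherwise

$$\frac{u}{2h(u)}\le\int_{u/2}^u\frac{d\tau}{h(\tau)}\longrightarrow0.$$

Then $h\le2\sqrt g$ for large $u$, so $\int^\infty du/\sqrt g<\infty$, which is a contradiction.

Let $\rho\in C_c^\infty(1,2)$ be a probability density, and put

$$H(u)=\int h(u\tau)\rho(\tau)\,d\tau=\frac1u\int h(s)\rho(s/u)\,ds.$$

The first formula gives $h\le H\le Ch$ and $uH'\ge H/2$. The second shows that $H$ is smooth and that $|u^jH^{(j)}|\le CH$. So $H$ is admissible. Since $|g'|\le Cg/u\le CH^2/u$, Theorem 3 applies with $D=0$.

**The convergent case.** For large $\mu$, let $X$ solve $X''=f(X)$ with $X(0)=\mu$ and $X'(0)=0$. For $s\ge\mu$, integration over $[(s+\mu)/2,s]$ shows that

$$\int_\mu^sf\ge\tfrac14(s^2-\mu^2)\,g(\log(s/2)).$$

Thus $X$ tends to $+\infty$ at both ends of its interval of existence $(-l,l)$, where

$$l=\int_\mu^\infty\Big(2\int_\mu^sf\Big)^{-1/2}ds\le\frac C{\sqrt{g(\log(\mu/2))}}+C\int_{\log\mu}^\infty\frac{du}{\sqrt{g(u)}}.$$

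The right side tends to $0$ as $\mu\to\infty$. Fix $\mu$ so large that, after a translation, the cube $I=(-l,l)^d$ is relatively compact in $\Omega\setminus\overline\omega$.

Put $Z(x)=\sum_iX(x_i)$. Since $f(s)/s$ increases on $[\mu,\infty)$,

$$\Delta Z=\sum_if(X(x_i))\le f(Z).$$

Also $Z\ge1$ in $I$, $Z\to\infty$ at $\partial I$, and $f(-Z)=-f(Z)$. By comparison, every trajectory starting from $y_0\equiv1$ satisfies $|y|\le Z$ on $(0,T)\times I$.

Test (1) against a fixed $\eta\in C_c^\infty(I)$ with $\int\eta=1$. This gives $\big|\frac d{dt}\int_\Omega y\eta\big|\le C_0$, with $C_0$ independent of $v$ and $T$. Hence $y(T)\neq0$ whenever $T<1/C_0$. ∎

## 8. Proof of Proposition 4

We follow the three steps of [13]: reach a nonnegative state, let it decay, and apply local controllability. Only the first step needs a new argument.

Take $T\le1$, $\bar y$ and $F$ as in (2), with $y^*=v^*=0$. Define

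$$\Phi(\tau)=\exp(e^\tau)-e-e\tau\quad(\tau\ge0),\qquad\Phi(\tau)=0\quad(\tau<0).$$

Then $\Phi\ge0$ and $\Phi\in W^{2,\infty}_{\rm loc}(\mathbb R)$. For $\tau>0$,

$$0\le\Phi'\le\Phi'',\qquad1\le(\Phi+e)\log^2(\Phi+e)\le\Phi''.$$

Choose a smooth $\beta:[0,T]\to[0,1]$ with $\beta(0)=1$ and $\beta=0$ on $[T/3,T]$. Put $Z=\Phi(\lambda(\psi-\beta))$. This function vanishes at $t=0$ and on the lateral boundary. By (2),

$$L(\bar y+Z)+f(\bar y+Z)=LZ+f(\bar y+Z)-f(\bar y)-F. \tag{19}$$

On the set $\{\psi\le\beta\}\subset Q$ we have $t<T/3$ and $Z=0$, so (19) vanishes almost everywhere there. On the rest of $Q$, the inequalities for $\Phi$ and the growth bound on $f$ show that (19) is at most

$$\big(C\lambda-\lambda^2|\nabla\psi|^2\big)\,\Phi''(\lambda(\psi-\beta)).$$

For a fixed large $\lambda$, (19) is therefore at most $v_01_\omega$, for some constant $v_0>0$.

Use the constant control $v_0$. By comparison,

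$$\bar y+Z\le y\le\|y_0\|_\infty+v_0t.$$

So $y$ exists on $[0,T]$ and $y(T)\ge0$.

Now switch the control off. Comparison gives $0\le y(T+t)\le\gamma(t)$, where $\gamma$ is defined by $\int_{\gamma(t)}^\infty ds/f(s)=t$. The function $\gamma$ does not depend on $y_0$ and decreases to $0$.

Finally, there is $\delta>0$ such that every state of $L^\infty$ norm at most $\delta$ can be steered to $0$ in time $1$ by a bounded control [13, Theorem 1.3 and Remark 1.1]. Choose $t_1$ with $\gamma(t_1)\le\delta$. Then $T_*=t_1+2$ has the required property. ∎
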